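# Maximal connected subgroups of corank one in the Cremona group

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$, we classify the maximal connected algebraic subgroups of the Cremona group $\mathrm{Cr}_n$ whose maximal tori have dimension $n-1$. They are the connected automorphism groups of varieties whose Cox ring has the single relation $x_1y_1+x_2y_2=z_1^{l_1}\cdots z_m^{l_m}$, and their conjugacy classes correspond to explicit gradings of these rings. We also show that every connected algebraic subgroup of rank at least $n-1$ lies in a maximal one. For $n\ge4$, this bound on the rank is sharp.

## 1. Introduction

Throughout, $\mathbb K$ is an algebraically closed field of characteristic zero, $n\ge2$, and $\mathrm{Cr}_n$ is the group of birational transformations of $\mathbb P_n$. A *connected subgroup* of $\mathrm{Cr}_n$ always means a connected algebraic one, and *maximal* means maximal among these. The *rank* of a connected subgroup is the dimension of its maximal tori; it is at most $n$. The problem of finding the maximal subgroups goes back to Enriques. We solve it in rank $n-1$ for all $n$.

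The answer is given in terms of graded rings of two types:

$$
\begin{aligned}
\text{I.}\quad R&=\mathbb K[s_1,\dots,s_p],\\
\text{II.}\quad R&=\mathbb K[x_1,x_2,y_1,y_2,z_1,\dots,z_m,s_1,\dots,s_p]\,/\,\langle x_1y_1+x_2y_2-z^l\rangle .
\end{aligned}
$$

In type II we allow $p=0$, and $z^l=z_1^{l_1}\cdots z_m^{l_m}$ has positive exponents with $l_1+\dots+l_m\ge2$. Consider a grading of $R$ by an abelian group $K$ for which the variables and the relation are homogeneous. We call $R$ *admissible* if the following conditions hold.

- (a) The degrees of the variables generate $K$, and some homomorphism $K\to\mathbb Z$ is positive on all of them.
- (b) Each $s_k$ has the same degree as some monomial in the other variables.
- (c) In type II, we have $\deg x_1=\deg x_2$ and $\deg y_1=\deg y_2$. Moreover, each $z_j$ has the same degree as some monomial in the other variables which is divisible by $x_1$ or by $y_1$.

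The homogeneous fractions of degree zero of an admissible ring form a rational function field in $n(R):=\dim R-\operatorname{rk}K$ variables. The unit component of the group of degree preserving automorphisms of $R$ acts on this field. Its image is a connected subgroup $G(R)\subseteq\mathrm{Cr}_{n(R)}$, defined up to conjugacy.

**Theorem 1.1.** *The maximal connected subgroups of $\mathrm{Cr}_n$ of rank at least $n-1$ are described as follows.*

1. *Up to conjugacy, they are precisely the groups $G(R)$, where $R$ is admissible with $n(R)=n$. The rank of $G(R)$ is $n$ in type I and $n-1$ in type II.*
2. *The groups $G(R)$ and $G(R')$ are conjugate if and only if $R$ and $R'$ have the same type and there are an isomorphism $K\to K'$ and a bijection of the variables which match the degrees and, in type II, the three monomials of the relations.*

For instance, choose any positive integers $a_j,l_j$ with $l_1+\dots+l_m\ge2$ and set $d:=l_1a_1+\dots+l_ma_m$. Then the connected automorphism group of
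$$
V(x_1y_1+x_2y_2-z^l)\ \subseteq\ \mathbb P(d-1,\,d-1,\,1,\,1,\,a_1,\dots,a_m) \tag{1.1}
$$
is a maximal subgroup of rank $m+1$ in $\mathrm{Cr}_{m+2}$.

The maximal subgroups of $\mathrm{Cr}_2$ were determined by Enriques [En] and those of $\mathrm{Cr}_3$ by Umemura [Um]; see also Blanc, Fanelli and Terpereau [BFT]. In arbitrary dimension, Demazure [De] described the connected subgroups of rank $n$ by means of roots and toric varieties. Our statements in rank $n$ belong to his theory and we claim no novelty for them. We include their proofs because the case of rank $n-1$ needs them. The gradings of type I also appear in [AS], where they describe the complete toric varieties that are homogeneous in codimension one. For $n\ge4$ and smaller rank, particular classes of Mori fibre spaces and families of maximal subgroups have been studied by Blanc and Floris [BF], Floris and Zikas [FZ] and Kollár [Ko]. To our knowledge, Theorem 1.1 is the first complete classification below rank $n$ that holds in all dimensions.

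For $n\le3$, every connected subgroup of $\mathrm{Cr}_n$ lies in a maximal one. Blanc asked whether this persists in higher dimensions. Counterexamples were given by Fanelli, Floris and Zimmermann [FFZ] for $n\ge5$ and by Kollár [Ko] for $n=4$. We determine the largest rank in which counterexamples exist.

**Theorem 1.2.** *Every connected subgroup of $\mathrm{Cr}_n$ of rank at least $n-1$ is contained in a maximal one. For every $n\ge4$, there is a connected subgroup of rank $n-2$ which is contained in no maximal one.*

The new part is the first assertion. The examples for the second one combine constructions from [Ko] and [FFZ].

The proofs are organized around the open orbit $O$ of a connected subgroup. Section 2 relates maximality to the condition $\mathbb K[O]=\mathbb K$. Section 3 recalls Cox rings of varieties with a torus action of complexity one and the description of their automorphisms from [AHHL]. In Section 4 we show that a group of rank $n-1$ either lies in a group of rank $n$ or comes from a single relation $x_1y_1+x_2y_2=z^l$. The central step is Section 5: whenever $\mathbb K[O]\ne\mathbb K$, we construct a new invariant boundary divisor and a larger group which moves it. This process terminates, which gives Theorem 1.1 in Section 6. Section 7 treats rank $n-2$ and completes the proof of Theorem 1.2.

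## 2. Subgroups with an open orbit

This section provides three general tools: a termination argument, a criterion for maximality and a way to produce algebraic subgroups. We write $F$ for the function field of $\mathbb P_n$.

**Reminder 2.1.** See [BFT, Sections 2.3 and 2.4]. Every connected subgroup $G\subseteq\mathrm{Cr}_n$ is linear algebraic and acts regularly on some smooth projective variety with function field $F$. Conversely, if $X$ is normal and projective with function field $F$, then $\operatorname{Aut}(X)^0$ is a connected subgroup of $\mathrm{Cr}_n$.

If $G$ has an open orbit $O$, then $O$ does not depend on the model. Thus $A(G):=\mathbb K[O]$ is a well defined $G$-invariant subalgebra of $F$. Any connected subgroup $G'\supseteq G$ has an open orbit $O'\supseteq O$.

**Definition 2.2.** A connected subgroup $G$ with an open orbit is *stable* if $A(G')=A(G)$ holds for all connected subgroups $G'\supseteq G$.

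A connected subgroup containing a stable one is again stable.

**Lemma 2.3.** *Every connected subgroup with an open orbit is contained in a stable one.*

*Proof.* For an open orbit $O=G/H$, set
$$
\varepsilon(O):=\operatorname{rk}\operatorname{Cl}(O)-\operatorname{rk}\bigl(\mathbb K[O]^*/\mathbb K^*\bigr).
$$
By [KKV], there is an exact sequence $\mathbb X(H)\to\operatorname{Pic}(O)\to\operatorname{Pic}(G)$, where $\mathbb X(H)$ is the character group and $\operatorname{Pic}(G)$ is finite. Hence $\varepsilon(O)\le\operatorname{rk}G\le n$. Now let $G'\supseteq G$, and let $d$ be the number of prime divisors in $O'\setminus O$. The exact sequence
$$
1\to\mathbb K[O']^*\to\mathbb K[O]^*\to\mathbb Z^d\to\operatorname{Cl}(O')\to\operatorname{Cl}(O)\to0
$$
gives $\varepsilon(O')=\varepsilon(O)+d$. As $d=0$ implies $\mathbb K[O']=\mathbb K[O]$, an overgroup with the largest possible $\varepsilon$ is stable. ∎

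**Lemma 2.4.** *Let $G$ have an open orbit $O$ with $\mathbb K[O]=\mathbb K$. Let $Y$ be a normal projective model of $F$ which is isomorphic to $O$ in codimension one. Then $\operatorname{Aut}(Y)^0$ contains every connected subgroup $G'\supseteq G$. In particular, it is maximal.*

*Proof.* Every line bundle on the open orbit $O'$ of $G'$ has a $G'$-linearizable power [KKLV]. Suppose that $O'\setminus O$ contains a prime divisor $D$, and choose $g\in G'$ with $gD\ne D$. A positive multiple of $gD-D$ is principal. This gives a non-constant regular function on $O$, a contradiction.

Thus $O'$ and $Y$ are isomorphic in codimension one. Take an ample divisor $E$ on $Y$ whose transform on $O'$ is $G'$-linearizable. Then $G'$ acts on $\bigoplus_k\Gamma(O',kE)=\bigoplus_k\Gamma(Y,kE)$, and hence on $Y$. ∎

**Lemma 2.5.** *Let $A$ be a $K$-graded domain with $F$ as its field of homogeneous fractions of degree zero. Suppose that $A$ is generated by finite sets $\Omega_0,\dots,\Omega_q$ of homogeneous elements. Consider a torus acting on $A$ with these generators as eigenvectors, and finitely many locally nilpotent derivations $\delta$ of degree zero such that*
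$$
\delta(\Omega_i)\ \subseteq\ \operatorname{lin}(\Omega_i)+\mathbb K[\Omega_0,\dots,\Omega_{i-1}],\qquad i=0,\dots,q. \tag{2.1}
$$
*Then the torus and the groups $\exp(\mathbb K\delta)$ generate a connected algebraic subgroup of $\mathrm{Cr}_n$.*

*Proof.* Assign a positive weight $d_i$ to the elements of $\Omega_i$, and let $A_{\le e}$ be the span of the monomials of weight at most $e$. These spaces are finite dimensional. If the $d_i$ increase fast enough, they are invariant under the torus and all the $\delta$. For large $e$, the degree preserving automorphisms of $A$ stabilizing $A_{\le e}$ form a closed subgroup of $\mathrm{GL}(A_{\le e})$. Inside it, closed connected subgroups generate a closed connected subgroup. The latter acts rationally on $F$. ∎

## 3. Cox rings and root derivations

Here we collect the required facts on torus actions of complexity at most one. We then introduce an order on the variables of the Cox ring.

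**Construction 3.1.** See [Co], [HaHe], [HaSu] and [ADHL, Section 3.4]. Let $R$ be either a polynomial ring $\mathbb K[S_1,\dots,S_p]$ or a trinomial ring
$$
R=\mathbb K[T_{ij},S_k]\,/\,\langle T_i^{l_i}-a_iT_0^{l_0}-b_iT_1^{l_1};\ i=2,\dots,r\rangle .
$$
Here $r\ge2$, and the vectors $(1,0),(0,1),(a_i,b_i)$ are pairwise linearly independent. The monomials $T_i^{l_i}=T_{i1}^{l_{i1}}\cdots T_{in_i}^{l_{in_i}}$, where $i=0,\dots,r$, have positive exponents. We call them the *arms*.

Let $\Omega$ be the set of variables and $M$ a group of Laurent monomials in $\Omega$. In the trinomial case, we require that $\operatorname{rk}M>r$ and that the $T_i^{l_i}/T_0^{l_0}$, where $i\ge1$, are part of a basis of $M$. Set $N:=\operatorname{Hom}(M,\mathbb Z)$. For $\xi\in\Omega$, let $\rho_\xi\in N$ send a monomial to its exponent of $\xi$. Assume that the $\rho_\xi$ are primitive, pairwise distinct and generate $N_{\mathbb Q}$ as a cone.

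Choose a projective simplicial fan with rays through the $\rho_\xi$. Let $X$ be its toric variety or, in the trinomial case, the subvariety cut out by the relations. Then $X$ is normal, projective and rational, with class group $K=\mathbb Z^\Omega/M$ and Cox ring $R$. The diagonal automorphisms of $R$ induce an effective action of a torus $T$ on $X$. We have $\dim T=\dim X$ in the polynomial case and $\dim T=\dim X-1$ in the trinomial case.

**Reminder 3.2.** By the same references, every normal projective rational variety of dimension $n$ with an effective action of a torus of dimension at least $n-1$ has a Cox ring of this form. If $X$ is toric, we take the polynomial presentation. If $X$ is non-toric, then $T$ is a maximal torus of $\operatorname{Aut}(X)^0$, and *we always take a presentation in which no arm is a single variable*.

The $T$-invariant prime divisors are the divisors $D_\xi$ of the variables and, in the trinomial case, the members of the pencil spanned by the arms, other than the arms themselves. This pencil defines the rational quotient $X\dashrightarrow\mathbb P_1$ by $T$.

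We fix a homomorphism $K\to\mathbb Z$ which is positive on the degrees of all variables, and write $w(g)$ for the resulting *weight* of a homogeneous element $g$. All arms have the same weight $\mu$.

**Construction 3.3.** A *root derivation* of $R$ is a derivation $\delta$ of $K$-degree zero of one of the following two forms. In both cases $\delta$ annihilates all variables not mentioned.

1. *Vertical.* For one index $k$, we have $\delta(S_k)=h$, a monomial not involving $S_k$.
2. *Horizontal.* We are given an index $i_0$ and, for every $i\ne i_0$, a variable $c_i$ of the $i$-th arm. At most one $c_i$ has exponent greater than one. With $\partial_i:=\partial T_i^{l_i}/\partial c_i$ and a monomial $h$ involving none of the $c_i$, we have
$$
\delta(c_i)=\beta_i\,h\prod_{k\ne i,i_0}\partial_k,\qquad i\ne i_0 .
$$
The constants $\beta_i\in\mathbb K^*$ are determined, up to a common factor, by the requirement that $\delta$ annihilates the defining trinomials.

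Root derivations are locally nilpotent, and up to scalars there are finitely many. They are the derivations associated with Demazure roots in the toric case, and with the Demazure $P$-roots of [AHHL] otherwise. We always read $\delta(\xi)$ as the term given by the above formulas.

**Theorem 3.4.** See [Co, Corollary 4.7] and [AHHL, Section 2, Theorem 5.5, Corollary 5.11]. *Let $X$ be as in Reminder 3.2. Then $\operatorname{Aut}(X)^0$ is the image of the unit component of the group of degree preserving automorphisms of $R$. It is generated by $T$ and the groups $\exp(\mathbb K\delta)$, where $\delta$ runs through the root derivations.*

**Definition 3.5.** A root derivation $\delta$ *moves* a variable $\xi$ if $\delta(\xi)\ne0$. A variable is *moving* if some root derivation moves it, and *fixed* otherwise. We denote by $\tilde R$ the localization of $R$ at the fixed variables.

**Lemma 3.6.** *Assume that $X$ is toric or has a horizontal root derivation. Then $G=\operatorname{Aut}(X)^0$ has an open orbit. The $G$-invariant prime divisors are the $D_\xi$ with $\xi$ fixed, and $A(G)=\tilde R_0$.*

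*Proof.* A horizontal root derivation does not annihilate $T_i^{l_i}/T_{i_0}^{l_{i_0}}$ for $i\neq i_0$. This function generates $F^T$. So $F^G=\mathbb K$ in both cases, and there is an open orbit.

A locally nilpotent derivation preserves a principal ideal only if it annihilates the generator. Thus $D_\xi$ is invariant if and only if $\xi$ is fixed. A horizontal root derivation annihilates no member of the pencil except the arm $i_0$, so there are no further invariant prime divisors. The last claim follows. ∎

**Definition 3.7.** Let $\preceq$ be the preorder on $\Omega$ generated by the rule that $\eta\preceq\xi$ whenever $\eta$ occurs in $\delta(\xi)$ for some root derivation $\delta$. If $\eta\preceq\xi$, we say that $\xi$ *lies above* $\eta$. The equivalence classes of moving variables are called *blocks*. A block is *minimal* if it lies above no other block. A minimal block $B$ is *linear* if all root derivations map $\operatorname{lin}(B)$ into itself.

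**Remark 3.8.** If $\eta$ occurs in $\delta(\xi)$, then $w(\eta)\le w(\xi)$, with equality only if $\delta(\xi)\in\mathbb K^*\eta$. Hence the variables of a block $B$ have the same $K$-degree. For $\xi\in B$, each $\delta(\xi)$ is a scalar multiple either of a variable of $B$, or of a monomial in fixed variables and variables from strictly lower blocks.

## 4. Reduction to a single relation

We show that, with few exceptions, the connected automorphism group of a variety of complexity one lies in a subgroup of rank $n$. For surfaces, an embedding into the automorphism group of a toric surface is constructed in [HaHu, Section 12]. In this section $X$ is non-toric as in Reminder 3.2, and $G=\operatorname{Aut}(X)^0$.

**Proposition 4.1.** *Assume that $G$ lies in no connected subgroup of rank $n$. Then $r=2$ and, after renaming and rescaling the variables, the relation of $R$ reads*
$$
x_1y_1+x_2y_2=z^l .
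$$
*Here $x_1,x_2$ belong to a block $B_x$ and $y_1,y_2$ to a block $B_y$. Moreover, one of the following holds.*

- (Q) *We have $z^l=z_1z_2$ with $z_1\in B_x$ and $z_2\in B_y$, where $z_1=z_2$ is allowed.*
- (L) *All $z_j$ are fixed, and $B_x,B_y$ are linear minimal blocks.*
- (U) *The block $B_y=\{y_1,y_2\}$ is linear minimal, $B_x$ is not minimal, and no $z_j$ lies above $x_1$.*

*The four variables $x_i,y_i$ are distinct, except that $x_2=y_2$ is allowed in case* (L).

**Lemma 4.2.** *Suppose that, for a suitable numbering, every arm $i\ge2$ contains a variable $t_i$ of exponent one such that all its other variables are fixed. Suppose also that no variable of the arms $0$ and $1$ lies above one of the $t_i$. Then $G$ lies in a connected subgroup of rank $n$.*

*Proof.* Let $A$ arise from $R$ by inverting the monomials $T_i^{l_i}/t_i$ for $i\ge2$. The relations can then be solved for the $t_i$. So $A$ is a polynomial ring in the remaining variables, with some fixed ones inverted.

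Let $\Omega_0$ consist of these inverses and the fixed variables other than the $t_i$. Let $\Omega_1,\Omega_2,\dots$ be the blocks with the $t_i$ removed. List them in an order extending $\preceq$ in which the blocks lying above no $t_i$ come first.

For $\xi$ in one of these first blocks, $\delta(\xi)$ involves no $t_i$. By assumption, each $t_i$ is a polynomial in $\Omega_0$ and the first blocks. Thus Remark 3.8 gives (2.1). Apply Lemma 2.5 to the root derivations and the full diagonal torus of $A$. The image of this torus in $\mathrm{Cr}_n$ has dimension $n$ and contains $T$. ∎

**Lemma 4.3.** *If there is no horizontal root derivation, then $G$ lies in a connected subgroup of rank $n$.*

*Proof.* The rational quotient $\pi\colon X\dashrightarrow\mathbb P_1$ by $T$ is $G$-invariant. Choose a $G$-equivariant birational morphism $X'\to X$ such that $X'$ is smooth and projective and $\pi$ becomes a morphism. Blanchard's lemma [BSU, Proposition 4.2.1] gives $\operatorname{Aut}(X')^0=G$. Hence we may assume $X'=X$.

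As $X$ is birational over $\mathbb P_1$ to $\mathbb P_1\times T$, the morphism $\pi$ has a section. By smoothness, every fibre has a component of multiplicity one. The divisors of the arms are fibres, so every arm contains a variable of exponent one. All the $T_{ij}$ are fixed, and Lemma 4.2 applies. ∎

*Proof of Proposition 4.1.* By Lemma 4.3, there are horizontal root derivations. For any of them, all the $\partial_k$ are non-constant and $w(\partial_k)=\mu-w(c_k)$. Thus, for distinct $i,k\ne i_0$,
$$
w(c_i)+w(c_k)\ge\mu,\quad\text{with equality only if } r=2 \text{ and } h=1. \tag{4.1}
$$
Call an arm *dead*, *thin* or *thick* if its total degree in the moving variables is zero, one or at least two, respectively. A dead arm has index $i_0$ for every horizontal root derivation, so there is at most one. The *level* of a thin arm is the weight of its moving variable.

*Step 1: thin arms.* Let $t$ be the moving variable of a thin arm. We claim that any $T_{ij}\ne t$ lying above $t$ has strictly larger weight.

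Otherwise there is a chain from $T_{ij}$ to $t$ in which each variable is, up to a scalar, the image of its predecessor under a root derivation. If the image of a variable of an arm is a single variable, then it is proportional to some $\partial_k$. So the chain stays within the arms, and in its last step $t$ is proportional to $\partial_k$. Then the arm of $t$ equals $c_kt$ and is thick, a contradiction.

By this claim and Lemma 4.2, the following situation cannot occur:

$(*)$ There are two arms such that all other arms are thin, of level at least the weight of every moving variable in these two arms.

*Step 2: two quadratic arms.* There is a thick arm. Otherwise, take the dead arm, if present, and complete it to a pair by thin arms of the smallest levels; this gives $(*)$. Let $\omega$ be the largest weight of a moving variable in a thick arm.

Let $x$ be a moving variable of weight $\omega$ in a thick arm $i$. Choose a moving variable $y$ such that $xy$ divides this arm, and a root derivation $\delta$ moving $y$. By (4.1),
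$$
w(c_k)\ \ge\ \mu-w(y)\ \ge\ \omega\qquad\text{for all }k\ne i,i_0. \tag{4.2}
$$
Suppose that all these arms $k$ are thin. If the arm $i_0$ is thin of level greater than $\omega$, then $(*)$ holds for the arm $i$ and a thin arm of smallest level. Otherwise, $(*)$ holds for the arms $i$ and $i_0$.

Hence some arm $k\ne i,i_0$ is thick, and for this $k$ we have equality throughout (4.2). Consequently $r=2$, $h=1$, and the arm $i$ equals $xy$. Applying the same argument to $x':=c_k$ shows that the arm $k$ equals $x'y'$ for a variable $y'$. Now $\delta(y)\in\mathbb K^*y'$ and $\delta(x')\in\mathbb K^*x$, so $\deg y=\deg y'$ and $\deg x=\deg x'$. By the condition on exponents in Construction 3.3, at most one of the two arms is a square.

Thus the relation reads $x_1y_1+x_2y_2=z^l$, where possibly $x_2=y_2$, and
$$
\deg x_1=\deg x_2,\qquad \deg y_1=\deg y_2,\qquad w(x_i)=\omega,\qquad w(y_i)=\omega':=\mu-\omega\le\omega .
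$$
There are root derivations with $h=1$ moving the pairs $(x_1,y_2)$ and $(x_2,y_1)$. They give the blocks $B_x$ and $B_y$.

*Step 3: the third arm.* If $z^l$ is thin, then by Lemma 4.2 one of the $x_i,y_i$ lies above its moving variable. By Step 1, its level is then less than $\omega$. Together with (4.1) and the choice of $\omega$, this shows that in all cases
$$
\omega'\le w(z_j)\le\omega\qquad\text{for every moving } z_j .
$$

Suppose first that a root derivation moves some $z_j$ together with one of the $x_i,y_i$ of weight $\omega'$. Then (4.1) gives $w(z_j)=\omega$ and $h=1$. In particular $z^l$ is thick. Comparing weights and degrees yields $z^l=z_1z_2$ with $\deg z_1=\deg x_1$ and $\deg z_2=\deg y_1$, where possibly $z_1=z_2$.

We cannot have both $z_1=z_2$ and $x_2=y_2$, for then the primitive element $z_1^2/x_2^2$ of $M$ would be a square in $M$. Exchanging two arms if necessary, we achieve $x_2\ne y_2$. The root derivations with $h=1$ moving $(x_1,z_2)$ and $(y_1,z_1)$ show that (Q) holds.

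Now suppose that there is no such root derivation. If $\omega=\omega'$, then all $z_j$ are fixed. By (4.1), each root derivation sends each of the $x_i,y_i$ to a scalar multiple of one of them. If moreover $\deg x_1=\deg y_1$, the derivations moving $(x_1,x_2)$ and $(y_1,y_2)$ give $B_x=B_y$. Hence (L) holds, whether or not these degrees agree.

It remains to treat $\omega>\omega'$. By (4.1), the horizontal root derivations are, up to constants, of three kinds:

- the two derivations from the end of Step 2;
- derivations moving $(x_1,x_2)$, with $\delta(x_1)=hy_2$;
- derivations moving $(x_i,z_j)$, with $\delta(z_j)=hy_i$ and $\delta(x_i)=h\,\partial z^l/\partial z_j$.

So $B_y=\{y_1,y_2\}$ is linear minimal. If only the first kind occurs, then (L) holds.

Otherwise we verify (U). All variables occurring in some $\delta(z_j)$ have weight less than $\omega$, so no $z_j$ lies above $x_1$. If the second kind occurs, then $B_x$ lies above $B_y$. If the third kind occurs, then $B_x$ lies above a moving variable of $z^l$: for thick $z^l$ use the formula for $\delta(x_i)$, and for thin $z^l$ the beginning of this step. Hence $B_x$ is not minimal. ∎

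## 5. Enlarging the group

In this section $X$ is toric or as in Proposition 4.1, and $G=\operatorname{Aut}(X)^0$. We show that non-constant functions on the open orbit can be removed by passing to a larger group. As in [HaHu, Section 5], we handle a horizontal root derivation through Demazure roots of the ambient toric variety, here the Laurent monomials $\delta(\xi)/\xi$. Scalar factors are ignored when we regard these as elements of $M$.

**Proposition 5.1.** *If $A(G)\ne\mathbb K$, then $G$ is not stable.*

Choose a *leader* $\xi_B$ in every block $B$. In the non-toric case, take $y_1$ as the leader of $B_y$ and, if $B_x\ne B_y$, take $x_2$ as the leader of $B_x$. A monomial *meets* a block if it involves one of its variables.

**Lemma 5.2.** *Assume $A(G)\ne\mathbb K$. Then there is a primitive element $f\in M$ lying in $\tilde R$ whose moving variables are leaders of minimal blocks, such that one of the following holds.*

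1. *All blocks met by $f$ are linear.*
2. *We have $f=\xi_B/u$ with a non-linear minimal block $B$ and a monomial $u$ in the fixed variables. For $\xi\in B$, every $\delta(\xi)$ is a scalar multiple of $u$ or of a variable of $B$.*

*In case* (L), *we can take $f=x_2y_1/z^l$ if $B_x\ne B_y$, and $f$ with $f^d=y_1^2/z^l$, where $d\in\{1,2\}$, if $B_x=B_y$.*

*Proof.* The statement on case (L) is clear. In the other cases, suppose first that there is a monomial $g\ne1$ in $M\cap\tilde R$ meeting only linear minimal blocks, or no block at all. Replace each moving variable of $g$ by the leader of its block, and pass to the primitive element of $M$ on the same ray. This gives (1).

Suppose that there is no such monomial. By Lemma 3.6, there is some $g\ne1$ in $M\cap\tilde R$. If $g$ meets a non-minimal block $B$, choose $\xi\in B$ and $\delta$ such that $\delta(\xi)$ meets a strictly lower block. Replace one factor of $g$ from $B$ by $\delta(\xi)$. The result lies in $M\cap\tilde R$ and still involves a moving variable.

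Each step replaces a variable by strictly lower ones, so the process terminates. The final monomial meets only minimal blocks, and by assumption one of them, say $B$, is not linear. Then some $\delta(\xi)$ with $\xi\in B$ is a non-zero scalar multiple of a monomial $u$ in the fixed variables. A second such monomial $u'\ne u$ would give the excluded element $u/u'$. Thus (2) holds. ∎

We fix such an $f$, using the stated choice in case (L).

**Lemma 5.3.** *There is a $v\in N$ with the following properties.*

1. *We have $v(f)=-1$, and $v(\xi/\eta)=0$ whenever $\xi,\eta$ belong to the same block.*
2. *We have $v(\delta(\xi)/\xi)\ge0$ whenever a root derivation $\delta$ moves $\xi$.*
3. *In the non-toric case, $b:=v\bigl(z^l/(x_1y_1)\bigr)$ is non-negative. If $b>0$, then* (L) *or* (U) *holds and $y_1$ occurs in $f$.*

*Proof.* List the blocks in an order extending $\preceq$ which begins with the blocks met by $f$. In case (U), arrange that $B_x$ comes after $B_y$ and after all blocks containing some $z_j$. This is possible because $B_x$ is not minimal and none of these blocks lies above it.

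Start with any $v$ satisfying $v(f)=-1$ and run through the list. At a block $B$, first add integral multiples of the $\rho_\xi$, where $\xi\in B\setminus\{\xi_B\}$, to achieve $v(\xi/\xi_B)=0$. If $f$ meets $B$, then property (2) now holds for all $\xi\in B$; in the second case of Lemma 5.2, use $v(u/\xi_B)=1$.

If $f$ does not meet $B$, subtract in addition a large multiple of $\rho_B:=\sum_{\xi\in B}\rho_\xi$. By Remark 3.8, this establishes (2) for all $\xi\in B$. In case (U), for $B=B_x$, it also achieves $b\ge0$.

These modifications change neither $v(f)$ nor the values arranged at earlier blocks. So we end with (1) and (2).

We turn to (3). In case (Q), property (1) gives $b=0$. In case (L), it gives $b=1$ or $b=d$, according to the choice of $f$. In case (U), we have $b\ge0$, and we are done if $y_1$ occurs in $f$. Otherwise replace $v$ by $v+b\rho_{B_y}$. This preserves (1). As $B_y$ is linear minimal, it decreases none of the values in (2). The new value of $b$ is zero. ∎

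*Proof of Proposition 5.1.* In the toric case, set $b:=0$ and disregard the relation in what follows.

*Step 1: a new variable.* Introduce a variable $t$. For $g\in M$ set $g':=g\,t^{v(g)}$, and extend this map linearly to $\mathbb K[M]$. Let $M'$ be the image of $M$ and define
$$
R':=\mathbb K[\Omega,t][\xi^{-1};\ \xi\text{ fixed}]\,/\,\langle x_1y_1+x_2y_2-z^lt^b\rangle .
$$
Let $Q$ be the original trinomial. By Lemma 5.3, the new one equals $x_1y_1\cdot\bigl(Q/(x_1y_1)\bigr)'$. Hence the domain $R'$ is graded by $K':=\mathbb Z^{\Omega\cup\{t\}}/M'$, and $g\mapsto g'$ identifies $F$ with its field of homogeneous fractions of degree zero.

The diagonal automorphisms of $R$ extend to $R'$ by fixing $t$. A root derivation $\delta$ extends by
$$
\delta'(t):=0,\qquad \delta'(\xi):=\xi\cdot\bigl(\delta(\xi)/\xi\bigr)',\quad \xi\in\Omega .
$$
By Lemma 5.3 (2), no negative power of $t$ occurs. We have $\delta'(g')=\delta(g)'$ for all $g\in M$. Since $\delta(Q)=0$, the derivation $\delta'$ annihilates the new trinomial. It has degree zero and induces the same derivation of $F$ as $\delta$. It is locally nilpotent because its formulas are triangular in the variables, just as those of $\delta$.

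*Step 2: a new derivation.* Define $\theta$ by
$$
\theta(t):=f,\qquad \theta(x_1):=b\,z^lt^{b-1}f/y_1\quad\text{if }b>0,
$$
and let it annihilate all other variables. By Lemma 5.3 (3), these elements lie in $R'$. The derivation $\theta$ annihilates the new trinomial. It has degree zero because $f/t=f'\in M'$. As $f$ involves neither $t$ nor $x_1$, we have $\theta(f)=0$, and $\theta$ is locally nilpotent.

*Step 3: algebraicity.* We verify (2.1) for $\theta$ and all the $\delta'$. Let $\Omega_0$ consist of the fixed variables and their inverses. Continue with the blocks met by $f$, then $\{t\}$, and then the remaining blocks in the order used for Lemma 5.3.

For the remaining blocks, (2.1) holds for $\delta'$ by Remark 3.8 and Lemma 5.3 (1). It holds for $\theta$ because, in case (U), the block $B_x$ comes after all the $z_j$.

Consider the blocks met by $f$ and the variable $t$. In the first case of Lemma 5.2, the $\delta'$ act linearly on these blocks, and $\theta(t)=f$ is a polynomial in earlier generators. In case (L) with $b=1$, we moreover have $\theta(x_1)=x_2$ or $\theta(x_1)=y_1$, a variable of $B_x$. Only two situations are left:

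- the second case of Lemma 5.2, where $f=\xi_B/u$ and $b=0$;
- case (L) with $b=2$, where $B:=B_x=B_y$ and $f=\xi_B/u$ with $u^2=z^l$.

In both, we drop the set $\{t\}$ and add the generator $ut$ to $B$. Then $\theta(ut)=\xi_B$. In the first situation, each $\delta'(\xi)$ with $\xi\in B$ is a scalar multiple of $ut$ or of a variable of $B$. In the second, $\theta(x_1)=2ut$. So (2.1) holds in all cases.

By Lemma 2.5 and Theorem 3.4, there is a connected subgroup $G'\subseteq\mathrm{Cr}_n$ containing $G$ and $\exp(\mathbb K\theta)$.

*Step 4: conclusion.* The non-constant function $f\in A(G)$ corresponds to $f'=f/t$, and
$$
\exp(s\theta)(f')=\frac{f}{t+sf}=\frac{f'}{1+sf'} .
$$
For general $s\in\mathbb K$, the function $f'$ takes the value $-1/s$ on the open $G$-orbit. Then the right-hand side does not lie in $A(G)$. So $G'$ does not preserve $A(G)$, and hence $A(G')\ne A(G)$. ∎

## 6. The maximal subgroups

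We now combine the preceding sections to prove Theorem 1.1.

**Proposition 6.1.** *Every connected subgroup $G\subseteq\mathrm{Cr}_n$ of rank at least $n-1$ lies in a maximal subgroup $\operatorname{Aut}(Y)^0$, where $Y$ is normal, projective and has no $\operatorname{Aut}(Y)^0$-invariant prime divisor.*

*Proof.* We may enlarge $G$ at any time. By Reminder 2.1 and Lemmas 3.6 and 4.3, we may assume that $G$ has an open orbit. By Lemma 2.3, we may assume that it is stable. If $G$ lies in a connected subgroup of rank $n$, we replace it by that subgroup. Finally, we regularize and achieve $G=\operatorname{Aut}(X)^0$ with $X$ smooth and projective.

Now $X$ is toric or Proposition 4.1 applies. As $G$ is stable, Proposition 5.1 gives $A(G)=\mathbb K$. By Lemma 3.6, no element $g\ne1$ of $M$ has non-negative exponents in all moving variables. Thus the $\rho_\xi$ with $\xi$ moving generate $N_{\mathbb Q}$ as a cone. In particular, every arm contains a moving variable.

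Setting the fixed variables equal to one, we therefore obtain new input data for Construction 3.1, with the same lattice $N$. The resulting variety $Y$ is isomorphic in codimension one to the complement of the fixed $D_\xi$ in $X$, and hence to the open $G$-orbit. Lemma 2.4 gives the assertion. ∎

*Proof of Theorem 1.1.* Let $G$ be maximal of rank at least $n-1$. By Proposition 6.1, we have $G=\operatorname{Aut}(Y)^0$, and all variables of the Cox ring $R$ of $Y$ are moving. Condition (a) is clear, and (b) expresses that the $S_k$ are moving. So, in rank $n$, the ring $R$ is admissible of type I.

In rank $n-1$, Proposition 4.1 applies by maximality. Case (L) is excluded, since it has fixed variables. Thus $R$ is of type II, with $\deg x_1=\deg x_2$ and $\deg y_1=\deg y_2$. A root derivation moving $z_j$ sends it to a multiple of $hx_i$ or $hy_i$, where $h$ does not involve $z_j$. This gives (c). In both cases, $G=G(R)$ by Theorem 3.4.

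Conversely, let $R$ be admissible and let $M$ be the group of Laurent monomials of degree zero. We check the assumptions of Construction 3.1.

- By (a), the $\rho_\xi$ generate $N_{\mathbb Q}$ as a cone.
- By (b) and (c), for every $\xi$ some element of $M$ has exponent $-1$ in $\xi$ and non-negative exponents otherwise. Hence the $\rho_\xi$ are primitive and pairwise distinct.
- In type II, evaluating $\rho_{x_1}$ and $\rho_{x_2}$ shows that $x_2y_2/(x_1y_1)$ and $z^l/(x_1y_1)$ are part of a basis of $M$. Since also $x_1/x_2\in M$, we have $\operatorname{rk}M>2$.

So $R$ is the Cox ring of a projective rational variety $Y$ of dimension $n(R)$, and $G(R)=\operatorname{Aut}(Y)^0$. In type I, $Y$ is toric. In type II, $R$ is singular, so $Y$ is non-toric and $G(R)$ has rank $n-1$.

All variables are moving. For the $s_k$, this is (b). For the $x_i,y_i$, use the derivations with $h=1$ moving $(x_1,y_2)$ and $(x_2,y_1)$. For $z_j$, we may assume by symmetry that $\deg z_j=\deg(hy_1)$ with $h$ not involving $z_j$. After replacing $x_1$ by $x_2$ in $h$, there is a root derivation moving $(x_1,z_j)$ with $\delta(z_j)=hy_1$.

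By Lemma 3.6, the group $G(R)$ has an open orbit whose complement has codimension at least two. By Lemma 2.4, it is maximal. This proves (1).

We turn to (2). Data as in the statement give, after rescaling variables, a graded isomorphism $R\to R'$, and hence a conjugation.

Conversely, a birational map conjugating $G(R)$ to $G(R')$ identifies the open orbits. It is therefore an isomorphism in codimension one $Y\dashrightarrow Y'$. Composing with an element of $G(R')$, we may assume that it conjugates $T$ to $T'$. It then induces an isomorphism $K\to K'$ of class groups and a compatible bijection of the torus invariant prime divisors.

In type I, these divisors correspond to the variables. In type II, the $s_k$ correspond to the invariant prime divisors dominating the rational quotient $\mathbb P_1$. The three monomials of the relation correspond to the reducible or non-reduced members of the quotient pencil, with the exponents as multiplicities. This gives the required bijection. ∎

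**Corollary 6.2.** *The maximal subgroups of $\mathrm{Cr}_n$ of rank at least $n-1$ form countably many conjugacy classes. Each of them has an open orbit without non-constant regular functions.*

**Example 6.3.** We determine the admissible rings of type II with $n(R)=3$. The group $K$ is generated by the degrees of the minimal blocks, and a minimal block of variables $s_k$ has at least two elements.

In case (U), we obtain $\operatorname{rk}K\le1+p/2$ and thus $n(R)\ge2+m+p/2$. So $m=1$, $p=0$, and we arrive at the hypersurfaces (1.1) with parameters $a_1\ge1$ and $l_1\ge2$. In case (Q), the same count gives the flag variety of $\mathrm{SL}_3$ and the quadric threefold; the latter is (1.1) with $(a_1,l_1)=(1,2)$.

This agrees with Umemura's families [J11], [J4] and [P2]; see [BFT, Section 1.3].

## 7. Subgroups of corank two

Finally, we show that the bound in Theorem 1.2 is sharp. The example is a variant of Kollár's ruled varieties over Umemura quadric fibrations [Ko], and products with projective groups are used as in [FFZ]. We give direct proofs, regarding the Lie algebra of a connected subgroup as a finite dimensional space of derivations of the function field.

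**Lemma 7.1.** *Let $Z$ be a rational variety and $d\ge1$. Every connected subgroup $G\subseteq\operatorname{Bir}(Z\times\mathbb P_d)$ containing $\mathrm{PGL}_{d+1}$ equals $G_1\times\mathrm{PGL}_{d+1}$ for a connected subgroup $G_1\subseteq\operatorname{Bir}(Z)$.*

*Proof.* The union of the polar divisors of the vector fields in $\mathfrak g=\operatorname{Lie}(G)$ is $\mathrm{PGL}_{d+1}$-invariant. Hence these fields are regular on $U\times\mathbb P_d$ for some open $U\subseteq Z$, and
$$
\mathfrak g\ \subseteq\ \operatorname{Der}\mathbb K(Z)\ \oplus\ \bigl(\mathbb K(Z)\otimes\mathfrak{sl}_{d+1}\bigr).
$$
Decomposing into isotypic components gives $\mathfrak g=\mathfrak g_1\oplus(W\otimes\mathfrak{sl}_{d+1})$, with $\mathfrak g_1\subseteq\operatorname{Der}\mathbb K(Z)$ and a finite dimensional space $W\subseteq\mathbb K(Z)$ containing $1$. Taking brackets shows that $W$ is closed under multiplication. Thus $W=\mathbb K$, and we can take for $G_1$ the connected centralizer of $\mathrm{PGL}_{d+1}$ in $G$. ∎

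**Construction 7.2.** Let $Z\to\mathbb P_1$ be the Umemura quadric fibration associated with a square-free binary form of degree four. By [BFT, Theorems D, E and Corollary G], $Z$ is a rational threefold, and $\operatorname{Aut}(Z)^0=\mathrm{PGL}_2$ acts along the fibres and is maximal in $\operatorname{Bir}(Z)$.

Fix a non-constant invariant function $f\in\mathbb K(Z)$. Let $G_0\subseteq\mathrm{Cr}_4$ be the subgroup acting on $\mathbb K(Z)(z)$ which is generated by $\mathrm{PGL}_2$ and the maps
$$
z\mapsto\lambda z+\alpha+\beta f,\qquad\lambda\in\mathbb K^*,\quad\alpha,\beta\in\mathbb K .
$$
It is connected of rank two.

**Proposition 7.3.** *No connected subgroup $G\subseteq\mathrm{Cr}_4$ containing $G_0$ is maximal.*

*Proof.* Scaling $z$ grades the Lie algebra $\mathfrak g$ of $G$. An element of $\mathfrak g_j$ has the form $z^j(\eta+az\partial_z)$ with $\eta\in\operatorname{Der}\mathbb K(Z)$ and $a\in\mathbb K(Z)$. We have $\partial_z\in\mathfrak g$ and
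$$
[\partial_z,\ z^j(\eta+az\partial_z)]=z^{j-1}\bigl(j\eta+(j+1)az\partial_z\bigr). \tag{7.1}
$$
As $\mathfrak g$ is finite dimensional, iterating (7.1) shows that its negative part equals $W\partial_z$ for a finite dimensional space $W\subseteq\mathbb K(Z)$ containing $1$ and $f$.

The centralizer of the scalings in $G$ acts on $\mathbb K(Z)$, and by maximality it acts through $\mathrm{PGL}_2$. If $az\partial_z\in\mathfrak g$, then $aW\subseteq W$, so $a$ is constant. Hence $\mathfrak g_0=\mathfrak{sl}_2\oplus\mathbb Kz\partial_z$.

Now let $z(\eta+az\partial_z)\in\mathfrak g_1$. For $g\in\{1,f\}$, its bracket with $g\partial_z$ gives
$$
g\eta+\bigl(2ag-\eta(g)\bigr)z\partial_z\ \in\ \mathfrak g_0 .
$$
Thus $\eta$ and $f\eta$ lie in $\mathfrak{sl}_2$. The elements $\eta$ with this property form an ideal of $\mathfrak{sl}_2$. This ideal is proper, since $f$ is transcendental over $\mathbb K$. So $\eta=0$. Then $a$ and $af$ are constant, which forces $a=0$. By (7.1), the whole positive part of $\mathfrak g$ vanishes.

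We conclude $G=W\rtimes(\mathrm{PGL}_2\times\mathbb K^*)$. Replacing $W$ by $W+fW$ gives a strictly larger connected subgroup. ∎

*Proof of Theorem 1.2.* The first assertion is Proposition 6.1. For the second, take $G_0$ if $n=4$, and $G_0\times\mathrm{PGL}_{n-3}$ if $n\ge5$. This group has rank $n-2$. By Proposition 7.3 and Lemma 7.1, it lies in no maximal subgroup. ∎

**Remark 7.4.** Corollary 6.2 does not extend to rank $n-2$ either. For $n\ge3$, Construction 7.2 and Lemma 7.1 show that $\mathrm{PGL}_2\times\mathrm{PGL}_{n-2}$, acting on $Z\times\mathbb P_{n-3}$, is a maximal subgroup of rank $n-2$ without an open orbit.
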